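\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{thm}{Theorem}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\cc}{\mathsf{c}}
\newcommand{\sn}{\mathsf{s}}
\newcommand{\Em}[1]{\textbf{#1}}

\begin{document}
\title{Random bonds, the Y-Delta move and an exact\\ quenched free energy for the planar Ising model}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We compute the quenched free energy of the Ising ferromagnet on the square,
triangular and honeycomb lattices when the couplings are independent with
densities proportional to $(\sinh 2J)^{\theta-1}$, where $\pi\theta$ is a
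rhombus angle of the lattice. For i.i.d.\ couplings on $\Z^2$ with density
proportional to $(\sinh 2J)^{-1/2}$, the free energy per site is
$\frac12+\frac\pi4+\frac12\log 2$.

The Ising Y-Delta move shows that these product laws
are preserved when a cube is added to a stepped surface. The same move acts on
a free-fermion height model, and we show that it determines the minimum of the
quenched surface tension of that model. The proof uses no replicas and no
analyticity assumption.
\end{abstract}

\section{Introduction}

\subsection{Overview}

The Ising model on a finite graph $(V,E)$ with couplings $J_e>0$ has partition
function
$$Z=\sum_{\omega\in\{\pm1\}^V}\exp\Big(\sum_{uv\in E}J_{uv}\,\omega_u\omega_v\Big).$$
In the \emph{random-bond} model the graph is a large piece of a lattice and the
$J_e$ are independent, with integrable laws depending only on the direction of
$e$. Deleting an edge changes $\log Z$ by at most $J_e$. Cutting into blocks
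and applying the law of large numbers therefore shows that $|V|^{-1}\log Z$
converges, almost surely and in mean, along the dilates of any polygon. The
limit $F$ does not depend on the polygon and is called the \emph{quenched free
energy}.

For constant couplings on $\Z^2$, $F$ was found by Onsager \cite{Ons}. It is a
long-standing problem to evaluate $F$ for a model whose disorder is truly
two-dimensional. To our knowledge this has not been done for any nonconstant
i.i.d.\ law on $(0,\infty)$, on any of the three regular lattices. We do it here
for one such law on each lattice, and for their anisotropic versions.

Kenyon and Pemantle \cite{KP} showed that the Ising
Y-Delta move is a special case of a local move for dimers. Once square roots
are placed on the faces of a cube, Kashaev's relation \cite{Kas} becomes a
rational recurrence, a specialization of the \emph{hexahedron recurrence}, and
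one step of the recurrence adds a cube to a stepped surface. We apply the
Y-Delta move, written in their variables, to random initial data.

\subsection{Results}

For $0<\theta<1$ let $\mu_\theta$ be the probability measure on $(0,\infty)$
with density proportional to $(\sinh 2J)^{\theta-1}$. Equivalently,
$\tanh^2 2J$ has the law $\mathrm{Beta}(\frac\theta2,\frac{1-\theta}2)$. Put
\begin{equation}\label{Phi}
\Phi(\theta)=\frac\pi8\tan\frac{\pi\theta}2
 +\frac\theta4\int_0^1\frac{x^\theta+x^{-\theta}}{1+x}\,dx .
\end{equation}

\begin{thm}
Let the couplings be independent, with law $\mu_{\theta_i}$ on the edges in the
$i$th lattice direction. The quenched free energy per site is
$$\begin{array}{lll}
\frac12\log2+\Phi(\theta_1)+\Phi(\theta_2)
 &\text{(square),}&\text{if }\theta_1+\theta_2=1,\\[.8ex]
\frac12\log2+\sum_{i=1}^3\Phi(\theta_i)
 &\text{(triangular),}&\text{if }\theta_1+\theta_2+\theta_3=1,\\[.8ex]
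\frac12\log2+\frac12\sum_{i=1}^3\Phi(\theta_i)
 &\text{(honeycomb),}&\text{if }\theta_1+\theta_2+\theta_3=2.
\end{array}$$
In the i.i.d.\ cases $\theta_i=\frac12,\frac13,\frac23$ these are respectively
$$\frac12+\frac\pi4+\frac{\log2}2,\qquad \frac34+\frac{\sqrt3\,\pi}8,\qquad
\frac38+\frac{3\sqrt3\,\pi}{16}+\log 2 .$$
\end{thm}

The temperature is absorbed into the couplings, so each law is solved at one
temperature only. Kramers--Wannier duality exchanges $\mu_\theta$ and
$\mu_{1-\theta}$. On the square lattice this temperature is therefore the
self-dual one, where the phase transition is predicted to lie \cite{Fis}. We
neither use nor prove criticality.

\subsection{Statistical mechanical background}

Earlier exact results on random bonds are of other kinds. In the models of
McCoy and Wu \cite{MW} and of Shankar and Murthy \cite{SM} the disorder is
constant along rows, which reduces the problem to products of $2\times2$
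matrices. On the Nishimori line of a spin glass, gauge symmetry gives the
internal energy but not the free energy \cite{Nis}. The degenerate case
$J\in\{0,\infty\}$ amounts to counting percolation clusters, treated at
criticality by Temperley and Lieb \cite{TL}. Recent work on weak disorder
\cite{OAI} concerns the scaling limit of interfaces.

Several of our tools have antecedents. Independence preserved by a local move
underlies the log-gamma polymer \cite{Sep} and the Gamma-disordered Aztec
diamond of Duits and Van Peski \cite{DVP}, the work closest to ours. Their
partition function is a product of independent variables, owing to the shape of
the domain. No such product is available here. Our invariance
(Proposition~\ref{law}) is a random form of Baxter's $Z$-invariance
\cite{Bax}. It is formally the $d=0$ case of the Yang--Baxter equation for the
$so(d)$ spinor $R$-matrix, which Chicherin, Derkachov and Isaev \cite{CDI}
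derived from a local Yang--Baxter relation. Reshetikhin and Sridhar \cite{RS}
showed, without disorder, that commuting transfer matrices make limit shapes
integrable. Section~\ref{sec:states} gives a statement in that spirit which
needs no smoothness; compare also the closure relation of \cite{LN}.

Section~\ref{sec:model} passes from spins to heights and proves the invariance.
Section~\ref{sec:tension} lifts it to the surface tension.
Section~\ref{sec:states} constructs linear limit shapes which are consistent in
many lattice directions at once. In Section~\ref{sec:main} the Fourier
coefficients of these shapes produce two positive semidefinite matrices, and
their positivity determines the free energy.

\section{Ising model with Beta couplings}\label{sec:model}

\subsection{Definitions}

A \Em{tiling} $T$ is an edge-to-edge tiling of a polygon by unit rhombi, with
vertices properly colored black and white. Its Ising model lives on the set $V$
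of black vertices and has one edge for each rhombus. The couplings are
independent, and a rhombus with angle $\pi\theta$ at its black corners has
$J\sim\mu_\theta$.

Define $\varphi\in(0,\pi/2)$ by $\tan\varphi=\sinh2J$. Its law $\nu_\theta$ has
density proportional to $\sin^{\theta-1}\varphi\,\cos^{-\theta}\varphi$. We call
$\varphi$ the \Em{label} of the black corners and $\pi/2-\varphi$ the label of
the white corners. Since $\pi/2-\varphi\sim\nu_{1-\theta}$, a corner of angle
$\pi\theta$ has a label of law $\nu_\theta$ whatever its color. With
$\psi=\Gamma'/\Gamma$,
$$-\E\log\sin\varphi=L(\theta):=\tfrac12\big(\psi(\tfrac12)-\psi(\tfrac\theta2)\big),
\qquad -\E\log\cos\varphi=L(1-\theta).$$

\subsection{Height functions}

A \Em{height function} is an integer function $h$ on the vertices, even on
black and odd on white, which changes by $\pm1$ along each side of a rhombus.
It can differ across at most one diagonal of a given rhombus. If it does, the
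rhombus has weight equal to the cosine of the label at the ends of that
diagonal. Otherwise the weight is $1$. Let $w(h)$ be the product of the weights.
This is a free-fermion six-vertex model, equivalent to a bipartite dimer model.
The following identity is standard \cite{Dub,BdT}.

\begin{lemma}\label{boson}
Let $V^\circ$ be the set of interior black vertices, and let $Z^+$ be the
partition function with all other spins fixed to $+1$. Then
$$ZZ^+=2^{|V^\circ|}\prod_e\cosh 2J_e\ \sum_h w(h),$$
where $h$ runs over height functions modulo even constants.
\end{lemma}

\begin{proof}
Let $\omega$ be the configuration counted in $Z^+$ and $\xi\omega$ the one
counted in $Z$. An edge $uv$ contributes $\cosh 2J\cos\varphi$ if
$\xi_u\ne\xi_v$, and $\cosh2J\,(1+\omega_u\omega_v\sin\varphi)$ otherwise.
Expand and sum over $\omega$. This gives the factor $2^{|V^\circ|}$ and forces
the edges carrying $\sin\varphi$ to have even degree on $V^\circ$. Such an edge
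set is the set of rhombi where a configuration $\xi^*$ of white spins, unique up
to sign, disagrees across the white diagonal. Read $\xi$ as $h\equiv0,2$ and
$\xi^*$ as $h\equiv1,3\pmod4$. The pair lifts to a height function exactly when
no rhombus has a disagreement across both diagonals.
\end{proof}

For a finite nonempty nonrandom set $\HH$ of height functions put
$$W(\HH)=\E\log\sum_{h\in\HH}w(h),$$
and write $W(T)$ when the sum is the one in Lemma~\ref{boson}. If $T$ has
perimeter $O(n)$ and uses a fixed finite set of directions, then
\begin{equation}\label{ZW}
2\,\E\log Z=|V|\log2+\sum_eL(1-\theta_e)+W(T)+O(n).
\end{equation}

\subsection{The Y-Delta move}

Suppose three rhombi meet at a vertex with angles $\pi\theta_i$, so that
$\theta_1+\theta_2+\theta_3=2$, and let $\varphi_i$ be their labels there.
Adding a cube replaces them by their translates, which meet at a new vertex with
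the same angles. Below, $\{i,j,k\}=\{1,2,3\}$ and $t_i=\tan\varphi_i$.

In the variables of \cite[Section 6]{KP}, normalize the values at the old vertex
and its three neighbors to be $1$. The other three vertices of the hexagon then
carry $t_i^2$, and the three faces carry $X_i=\sec\varphi_i$. The recurrence
assigns to the new faces and the new vertex the values
$$X_i'=X_i+X_jX_k,\qquad D=X_1^2+X_2^2+X_3^2+2X_1X_2X_3-1 .$$
Write $P=t_1t_2t_3$. Expanding with $t_i^2=X_i^2-1$ gives
\begin{equation}\label{hex}
\begin{gathered}
X_i'^{\,2}=D+t_j^2t_k^2,\qquad t_i^2X_i'+X_j'X_k'=DX_i,\\
X_1'X_2'X_3'+P^2=D\,(X_1X_2X_3+1).
\end{gathered}
\end{equation}
By the first identity we may define labels at the new vertex by
$\cos\varphi_i'=t_jt_k/X_i'$ and $\sin\varphi_i'=\sqrt D/X_i'$.

\begin{lemma}\label{YB}
For any heights on the boundary of the hexagon, the total weight of the three
old rhombi is $R$ times that of the three new ones, where
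$$R=\frac{X_1'X_2'X_3'}{D\,X_1X_2X_3}.$$
The map $\varphi\mapsto\varphi'$ is an involution of $(0,\pi/2)^3$.
\end{lemma}

\begin{proof}
Write $c_i,s_i$ for $\cos\varphi_i,\sin\varphi_i$. There are four cases,
according to which of the two color classes on the boundary have constant
height. The required identities are
\begin{equation}\label{four}
\begin{aligned}
1+c_1c_2c_3&=R\,(1+c_1'c_2'c_3'),&\qquad c_i+c_jc_k&=R\,s_j's_k',\\
s_js_k&=R\,(c_i'+c_j'c_k'),& c_is_js_k&=R\,c_i's_j's_k'.
\end{aligned}
\end{equation}
The two on the right follow from the definitions and the two on the left from
\eqref{hex}. The system is symmetric in primed and unprimed variables (with
$R\mapsto1/R$) and implies $c_i'=c_is_js_k/(c_i+c_jc_k)$. Hence the map is an
involution.
\end{proof}

\begin{proposition}[adding a cube preserves the law]\label{law}
The map $\varphi\mapsto\varphi'$ preserves
$\nu_{\theta_1}\otimes\nu_{\theta_2}\otimes\nu_{\theta_3}$, and $\E\log R=0$.
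\end{proposition}

\begin{proof}
In the coordinates $X_i$ the density is proportional to
$\prod t_i^{\theta_i-2}$. We have $t_i'=\lambda t_i$ with $\lambda=\sqrt D/P$.
Since $\sum\theta_i=2$, the density at the image point is $\lambda^{-4}$ times
the original one. The new coordinates are
$Y_i=\sec\varphi_i'=(X_i+X_jX_k)/(t_jt_k)$, and
$$\frac{\partial Y_i}{\partial X_i}=\frac{t_i}P,\qquad
\frac{\partial Y_i}{\partial X_j}=-\frac{t_i}{P}\,\frac{t_i}{t_j}\,Y_k .$$
The Jacobian is thus $P^{-2}(1-\sum Y_i^2-2Y_1Y_2Y_3)=-D'/P^2$, where $D'$ is
$D$ evaluated at $Y$. Because the map is an involution,
$\sqrt{D'}/(\lambda^3P)=1/\lambda$. So $D'/P^2=\lambda^4$, and the law is
preserved. The last identity in \eqref{four} then gives $\E\log R=0$.
\end{proof}

\section{Surface tension}\label{sec:tension}

\subsection{Variational principle}

Identify $\Z^2$ with the rhombic lattice whose basis vectors make an angle
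$\pi\theta$. Given $\theta_{12}+\theta_{23}+\theta_{31}=2$, identify stepped
surfaces in $\Z^3$ with tilings in which $e_i,e_j$ make the angle
$\pi\theta_{ij}$. The boundary of a box with integer sides has a \Em{lower half}
$\Sigma^-$ and an \Em{upper half} $\Sigma^+$. Each consists of three rectangles,
and the two share a hexagonal boundary.

Let $\Sigma$ be the unit square or one of $\Sigma^\pm$. A continuous function
$u$ on $\Sigma$ is \Em{admissible} if on each rectangle it is $1$-Lipschitz in
each coordinate. Let $\HH_n(u,\epsilon)$ be the set of height functions on
$n\Sigma$ with $|h(x)-nu(x/n)|\le\epsilon n$ everywhere. For $s\in[-1,1]^2$ let
$\ell_s(x)=s\cdot x$ on the unit square, and define the \Em{surface tension} by
$$-\sigma_\theta(s)=\inf_{\epsilon>0}\ \limsup_{n\to\infty}\ n^{-2}\,W(\HH_n(\ell_s,\epsilon)).$$
Put $\sigma_\theta=+\infty$ outside $[-1,1]^2$. From the definition,
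$\sigma_\theta$ is lower semicontinuous, and on the square
\begin{gather}
-\log2\le\sigma_\theta\le L(\theta)+L(1-\theta)\le C/\sin\pi\theta,\label{bound}\\
\sigma_\theta(s_1,s_2)=\sigma_\theta(s_2,s_1)=\sigma_\theta(-s_1,-s_2)
=\sigma_{1-\theta}(-s_1,s_2).\label{sym}
\end{gather}
The \Em{energy} of $u$ is $\En(u)=\int_\Sigma\sigma(\nabla u)$, with the
appropriate $\theta$ on each rectangle. We need the following quenched version
of the variational principle of \cite{CKP}.

\begin{proposition}\label{var}
\begin{enumerate}[(i)]
\item For admissible $u$ and $\epsilon>0$,
$$\liminf_n n^{-2}W(\HH_n(u,\epsilon))\ge-\En(u).$$
\item Let $\mathcal K$ be a compact set of admissible functions. If all members
of $\mathcal G_n$, rescaled and bilinearly interpolated, lie in $\mathcal K$,
then $\limsup_n n^{-2}W(\mathcal G_n)\le-\inf_{\mathcal K}\En$.
\end{enumerate}
\end{proposition}

\begin{proof}
Fix a small $\delta>0$. Almost every $x\in\Sigma$ is a point of
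differentiability of $u$ and a Lebesgue point of $\sigma(\nabla u)$. Given
tolerances $\kappa_x>0$, Vitali's theorem provides finitely many disjoint squares
covering all but area $\delta$, with the following properties. A square with
center $x$ has side $r\le\delta$; on it $u$ is within $\kappa_xr/2$ of its
tangent plane at $x$; and the mean of $\sigma(\nabla u)$ over it is within
$\delta$ of $\sigma(\nabla u(x))$.

$(ii)$ Choose $\kappa_x$ so that the $\limsup$ defining $-\sigma(\nabla u(x))$,
taken at $\epsilon=\kappa_x$, is within $\delta$ of the infimum. For small
$\epsilon$ and large $n$, the restriction of $h\in\HH_n(u,\epsilon)$ to each
square lies in a fixed translate of $\HH_m(\ell_{\nabla u(x)},\kappa_x)$, where
$m=nr+O(1)$. Weights are at most $1$, and each remaining height has at most two
values given a neighboring one. Hence
$$\limsup_n n^{-2}W(\HH_n(u,\epsilon))\le-\En(u)+O(\delta).$$
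Cover $\mathcal K$ by finitely many such neighborhoods. The logarithm of the
weight of a rhombus lies between $\log(\sin\varphi\cos\varphi)$ and $0$. By the
Efron--Stein inequality, each of the finitely many log partition functions has
variance $O(n^2)$. So the mean of their maximum is the maximum of their means up
to $O(n)$, which proves $(ii)$.

$(i)$ We use two elementary facts. Rounding a function that is $1$-Lipschitz
along edges down to integers of the right parity gives a height function. Also,
integers of the right parity on a subset of a lattice square extend to a height
function if they are $1$-Lipschitz for the $\ell^1$ distance.

Put $\kappa=\delta^2/8$ and $U=nu(\cdot/n)$. Let $Q$ be a lattice square of large
side $r$, with coordinates measured from its center, on which $U$ is within
$\kappa r$ of $a+s\cdot x$ for some $s\in[-1,1]^2$. Call $(1-\delta)^2Q$ the core
of $Q$. For $z\in\partial Q$ and $y$ in the core,
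$$|(1-\delta)s\cdot z-s\cdot y|\le\|(1-\delta)z-y\|_1\le\|z-y\|_1-\delta^2r/2 .$$
Indeed, replacing $z$ by $(1-\delta)z$ decreases $|z_j-y_j|$ by $\delta|z_j|$ if
$|z_j|\ge(1-\delta)r/2$, and otherwise increases it by at most
$\delta(1-\delta)r/2$; and some $|z_j|$ equals $r/2$. Consequently any heights in
the core within $\kappa r+O(1)$ of $(1-\delta)a+s\cdot x$ can be joined to the
rounding of $(1-\delta)U$ on $\partial Q$. This can be done independently in
squares with disjoint interiors, using the rounding elsewhere. If the sides are
at most $\delta n$, the result is within $O(\delta n)$ of $U$. Each rhombus
outside the cores costs at most $L(\theta)+L(1-\theta)$ in mean.

First take $u=\ell_s$. Fix a large $m$ with
$m^{-2}W(\HH_m(\ell_s,\kappa))\ge-\sigma(s)-\delta$, and use a grid of squares
whose cores just contain an $m\times m$ lattice square. Letting $n\to\infty$ and
then $\delta\to0$ gives $(i)$ for linear $u$. For general $u$ use the Vitali
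squares with $\kappa_x=\kappa$, and apply the linear case in each core.
\end{proof}

\begin{corollary}\label{convex}
The function $\sigma_\theta(s)$ is convex in $s$ and jointly continuous on
$(0,1)\times[-1,1]^2$. Its minimum in $s$ is attained at $0$. For the $n\times n$
tiling, $W(T)=-\sigma_\theta(0)n^2+o(n^2)$.
\end{corollary}

\begin{proof}
If $s$ lies between $s'$ and $s''$, approximate $\ell_s$ uniformly by sawtooth
functions with gradients $s',s''$. Then $(i)$ gives convexity. A finite lower
semicontinuous convex function on a polygon is continuous
\cite[Theorem 10.2]{Roc}. The laws $\nu_\theta$ increase stochastically with
$\theta$, and the monotone coupling gives
$$|\sigma_\theta-\sigma_{\theta'}|\le|L(\theta)-L(\theta')|+|L(1-\theta)-L(1-\theta')|.$$
Since $\sigma_\theta$ is even, $0$ is a minimizer. The last claim follows from
$(i)$ with $u=0$ and from $(ii)$.
\end{proof}

In particular $\En$ is convex, and lower semicontinuous under uniform
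convergence.

\subsection{Extreme slopes}

\begin{lemma}\label{side}
For $|s|\le1$,
$\sigma_\theta(s,1)=\frac{1+s}2L(1-\theta)+\frac{1-s}2L(\theta)$.
For $|s|<1$, $\sigma_\theta$ has no subgradient at $(s,\pm1)$ or $(\pm1,s)$.
\end{lemma}

\begin{proof}
Call the claimed value $\Lambda$. If $h\in\HH_n(\ell_{(s,1-\delta)},\epsilon)$,
then $h$ increases along all but a fraction $O(\delta+\epsilon)$ of the edges in
direction $2$. Take a rhombus on which it increases along both such edges, with
label $\varphi\sim\nu_\theta$. Its weight is $\cos\varphi$ if $h$ increases in
direction $1$, and $\sin\varphi$ otherwise. So
$\E\log w(h)=-n^2(\Lambda+O(\delta+\epsilon))$, and Jensen's inequality gives
\begin{equation}\label{jensen}
W(\HH_n)\ge\log|\HH_n|-n^2(\Lambda+O(\delta+\epsilon)).
\end{equation}
Each $\log w(h)$ is a sum of $n^2$ independent nonpositive terms with bounded
second moments. The exponential moment bound then gives, for $0<q\le1$,
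$$\E\max_h\big(\log w(h)-\E\log w(h)\big)\le q^{-1}\log|\HH_n|+Cqn^2 .$$
When $\delta=0$, $h$ is determined by one row and by its $O(\epsilon n^2)$
decreasing edges in direction $2$. Hence $\limsup_n n^{-2}\log|\HH_n|$ tends to
$0$ with $\epsilon$, and the formula follows.

Now let $|s|<1$, and let $g(x)$ be $sx$ rounded down to the parity of $x$. Let
$d(x)$ be the length of the longest nearest-neighbor path from $x$ along which
$g$ increases. Then $d(x)<p$ for an integer $p$ depending only on $s$. Divide
time into periods of length $pK$. In each period, mark each site $x$ at one
arbitrary integer time in the window $(d(x)K,(d(x)+1)K]$ of that period. Put
$$h(x,y)=g(x)+y-2\,\#\{\text{marks of $x$ up to time }y\}.$$
In each period a site is marked after its higher neighbors, so $h$ is a height
function. Its slope is $(s,1-\delta)$ with $\delta=2/(pK)$, and there are
$K^{\delta n^2/2+O(n)}$ choices. By \eqref{jensen},
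$\sigma_\theta(s,1-\delta)\le\Lambda+C\delta-\frac\delta2\log K$. Letting
$K\to\infty$ rules out a subgradient at $(s,1)$. The other sides follow from
\eqref{sym}.
\end{proof}

\subsection{Adding a macroscopic box}

\begin{proposition}\label{flip}
For every admissible $u$ on one half of a box there is an admissible $u'$ on the
other half with the same boundary values and $\En(u')\le\En(u)$.
\end{proposition}

\begin{proof}
Let $\mathcal G_n^\pm$ consist of all height functions on $n\Sigma^\pm$ whose
boundary values are within $\epsilon n$ of $nu(\cdot/n)$. One passes from
$n\Sigma^-$ to $n\Sigma^+$ by adding cubes one at a time. Lemma~\ref{YB} and
Proposition~\ref{law} give $W(\mathcal G_n^-)=W(\mathcal G_n^+)$. By
Proposition~\ref{var} and lower semicontinuity, there is an admissible function
on the other half with energy at most $\En(u)$ and boundary values within
$2\epsilon$ of $u$. Let $\epsilon\to0$ and use compactness.
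\end{proof}

\section{Linear limit shapes}\label{sec:states}

\subsection{States}

A real number $\alpha$ will denote the direction $e^{i\pi\alpha}$. We attach to
it a pair $p_\alpha=(\rho_\alpha,\gamma_\alpha)$, a slope and a conjugate
variable, with $p_{\alpha+1}=-p_\alpha$. For $\alpha<\beta<\alpha+1$ call
$p_\alpha$ and $p_\beta$ \Em{compatible} if
\begin{equation}\label{compat}
(-\gamma_\beta,\gamma_\alpha)\in\partial\sigma_{\beta-\alpha}(\rho_\alpha,\rho_\beta).
\end{equation}
By \eqref{sym} this is equivalent to the condition for $(\beta,\alpha+1)$, so it
is a condition on two classes modulo $1$. If $|\rho_\alpha|<1$, it forces
$|\rho_\beta|<1$ by Lemma~\ref{side}.

Let $A\subset\R$ be a union of finitely many, and at least two, classes modulo
$1$. A \Em{state} on $A$ is a pairwise compatible family
$(p_\alpha)_{\alpha\in A}$ with all $|\rho_\alpha|<1$. The zero family is a
state. Translation of the indices takes states to states. So does the reflection
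which assigns $(-\rho_\alpha,\gamma_\alpha)$ to $-\alpha$. Testing
\eqref{compat} at the points $(\rho_\alpha,\pm1)$ and using \eqref{bound} gives
\begin{equation}\label{apriori}
|\gamma_\alpha|\,(1-|\rho_\beta|)\,|\sin\pi(\beta-\alpha)|\le C
\qquad(\alpha,\beta\in A)
\end{equation}
with an absolute constant $C$.

\subsection{Adding a direction}

\begin{lemma}\label{three}
A state on two classes extends to any third class.
\end{lemma}

\begin{proof}
Choose representatives $\alpha_1<\alpha_2<\alpha_3<\alpha_1+2$ whose gaps
$\theta_{12},\theta_{23},\theta_{31}$ are less than $1$, with $\alpha_3$ in the
new class. Write $\sigma_{ij}$ for $\sigma_{\theta_{ij}}$ and define
\begin{align*}
\tau_0(s_1,s_2)&=\sigma_{12}(\rho_1+s_1,\rho_2+s_2)+\gamma_2s_1-\gamma_1s_2-C_0,\\
\tau_1(s,r)&=\sigma_{31}(r,\rho_1+s)+\gamma_1r-C_1,\\
\tau_2(s,r)&=\sigma_{23}(\rho_2+s,r)-\gamma_2r-C_2 .
\end{align*}
For $i=1,2$ let $H_i(s)=\min_r\tau_i(s,r)$, a convex function. Choose the
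constants so that $\tau_0(0,0)=H_1(0)=H_2(0)=0$. By hypothesis $\tau_0\ge0$. We
will show that
\begin{enumerate}[(a)]
\item $\tau_1(0,\rho_3)=\tau_2(0,\rho_3)=0$ for some $\rho_3$;
\item $H_1(s)+H_2(s)\ge0$ for all small $s$.
\end{enumerate}
By (b) there is a $\gamma_3$ with $H_1(s)\ge\gamma_3s$ and $H_2(s)\ge-\gamma_3s$
for all $s$. Together with (a), this says that $(\rho_3,\gamma_3)$ is compatible
with both given pairs.

Subtract $\rho_1x_1+\rho_2x_2$ from all admissible functions. In the rest of the
proof $\En$ has integrand $\tau_0(\partial_1u,\partial_2u)$ on horizontal faces,
and $\tau_i(\partial_iu,\partial_3u)$ on vertical faces parallel to $e_i$. Orient
the faces by $dx_1\wedge dx_2$, $dx_2\wedge dx_3$, $dx_3\wedge dx_1$. The linear
terms we have added make up the exact form
$du\wedge(\gamma_1dx_1+\gamma_2dx_2)$, so Proposition~\ref{flip} still holds. Put
$c=\min(1-|\rho_1|,1-|\rho_2|)>0$. The $\tau_i$ are bounded on their domains, and
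convexity gives $\tau_i(s,r)\ge\tau_i(0,r)-C|s|$ for $i=1,2$. Fix $r_i$ with
$\tau_i(0,r_i)=0$.

Let $m$ be a large integer and $M=m^2$. Divide the slab $[0,M]^2\times[0,m]$ into
$M^2$ columns of size $1\times1\times m$. A Young diagram $Y$ of columns
determines a stepped surface $\Sigma_Y$. It consists of the roof over $Y$, the
floor outside $Y$, and a wall along the staircase from $(M,0)$ to $(0,M)$ which
bounds $Y$. Adding a column replaces its lower half by its upper half. A
\emph{long wall} is a section $x_1=j$ or $x_2=j$ of the slab, with
$j\in\{0,\dots,M\}$. Each long wall lies in some $\Sigma_Y$ whose wall has at
most two other straight pieces.

\smallskip
\emph{Proof of (a).} On $\Sigma_\emptyset$ take $u=0$ on the floor, and
$u=r_ix_3\min(1,cx_i/m)$ on the wall parallel to $e_i$. The energy is $O(m^2)$.
Apply Proposition~\ref{flip} column by column. This extends $u$ to the faces of
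all columns, so that every $\Sigma_Y$ has energy at most $Cm^2$.

Since $u$ vanishes on the floor, $|u|\le m$. On a straight wall parallel to $e_i$
we therefore have $|\int\partial_iu|\le2m^2$. By Jensen's inequality its energy
is at least its area times $\tau_i(0,\bar r)$, minus $Cm^2$, where $\bar r$ is
the mean of $\partial_3u$ on the wall. Horizontal faces have nonnegative energy.
So every long wall satisfies $\tau_i(0,\bar r)\le Cm/M$. By convexity the same
bound holds for the average $\bar r_i$ of $\bar r$ over all long walls parallel
to $e_i$. Now $m\bar r_i$ is the mean of $u$ over the grid lines of the roof
parallel to $e_i$, and $u$ is Lipschitz on the roof. Hence
$|\bar r_1-\bar r_2|\le C/m$. Letting $m\to\infty$ gives (a).

\smallskip
\emph{Proof of (b).} We run the dual argument. Suppose a continuous function $g$
is given on each edge of each column, with no condition at the vertices. For a
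face $P$ put
$$\En^*(P)=\max_{u\text{ admissible on }P}\Big(\oint_{\partial P}g\,du-\En(u)\Big),$$
and extend $\En^*$ additively to unions of faces. Interior edges cancel, so
\begin{equation}\label{weak}
\En^*(\Sigma)\ge\oint_{\partial\Sigma}g\,du-\En(u)
\quad\text{for every admissible $u$ on $\Sigma$.}
\end{equation}

Consider the upper half $\Sigma^+$ of a column. Then $\En^*(\Sigma^+)$ is a
maximum over triples of admissible functions, one on each face, which we
normalize to vanish at the common vertex. These triples form a compact convex
set. The expression being maximized is concave and upper semicontinuous in the
triple, and continuous and affine in $g$. By the minimax theorem \cite{Sion}, the
infimum over $g$ on the three interior edges may be exchanged with the maximum.
The inner infimum is $-\infty$ unless the three functions agree on those edges.
Therefore
$$\inf\En^*(\Sigma^+)=\max_{u\text{ on }\Sigma^+}\Big(\oint g\,du-\En(u)\Big)
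\le\En^*(\Sigma^-),$$
by Proposition~\ref{flip} and \eqref{weak}. So when a column is added, $g$ can be
chosen on the three new edges in such a way that $\En^*$ increases by at most
$M^{-2}$.

To start, choose $\kappa_i\in\partial H_i(0)$. Take $g=0$ on all edges of the
floor, $g=\kappa_1x_3$ on the wall $x_2=0$, and $g=-\kappa_2x_3$ on the wall
$x_1=0$. By Stokes' theorem each face would then have $\En^*\le0$. The two
prescriptions conflict on the edge $x_1=x_2=0$; there we take $g=0$, at a cost of
$O(m^2)$. After extending $g$ to the slab, $\En^*(\Sigma_Y)\le Cm^2$ for all $Y$.

Testing with $u=0$ shows that horizontal faces have $\En^*\ge0$. On a straight
wall parallel to $e_i$, let $\chi(x_i)$ be the smaller of $1$ and $c/(2m)$ times
the distance to the ends of the wall. Apply \eqref{weak} with
$$u=sx_i+r(x_3-m)\chi(x_i),\qquad|s|\le c/2,\quad|r|\le1 .$$
Here $du=0$ along the ends and $g=0$ along the bottom. For a wall of length
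$\ell$ we obtain
\begin{equation}\label{wall}
\En^*(\text{wall})\ge(-1)^{i-1}s\int_{\rm top}g\,dx_i-\ell m\,\tau_i(s,r)-Cm^2 .
\end{equation}
With $(s,r)=(0,r_i)$ this is $\En^*\ge-Cm^2$. It follows that $\En^*\le Cm^2$ for
every long wall and for the entire roof.

Let $G_i$ be the mean of $g$ over the grid lines of the roof parallel to $e_i$,
the two outer lines having half weight. Averaging \eqref{wall} over long walls
and adding the cases $i=1,2$ gives
$$m\big(H_1(s)+H_2(s)\big)\ge s(G_1-G_2)-Cm^2/M .$$
Finally, test the unit square of the roof with center $y$ against
$u=\pm c(x_1-y_1)(x_2-y_2)$, and sum over the squares. This gives
$cM^2|G_1-G_2|\le Cm^2+CM^2$, so $G_1-G_2$ is bounded. Letting $m\to\infty$
gives (b).
\end{proof}

\begin{proposition}\label{extend}
Let $p$ be a state on $A$ and $\alpha\notin A$. The pairs $p_\alpha$ which extend
$p$ form a nonempty product of two compact intervals.
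\end{proposition}

\begin{proof}
Take $\beta\in A$ with $\beta<\alpha<\beta+1$, and let
$H(s)=\min_r(\sigma_{\alpha-\beta}(s,r)-\gamma_\beta r)$. Compatibility with
$p_\beta$ means that $\rho_\alpha$ attains the minimum defining $H(\rho_\beta)$,
and that $-\gamma_\alpha\in\partial H(\rho_\beta)$. This describes a product of
compact intervals. By Lemma~\ref{three} any two of these rectangles meet.
Intervals which meet pairwise have a common point, so all the rectangles meet.
\end{proof}

\subsection{Symmetric states}

A state is \Em{symmetric} if $A=-A$, $\rho$ is odd and $\gamma$ is even. On
$\frac12\Z$ this means $\rho_0=\gamma_{1/2}=0$. By \eqref{sym}, the symmetric
states on $\frac12\Z$ are the points $(\rho_{1/2},\gamma_0)$ on the graph of the
subdifferential of $\sigma_{1/2}(0,\cdot)$. This graph is a monotone curve. For
each $r\in(0,1)$ fix an arc $I_r$ of it joining the origin to a point with
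$\rho_{1/2}=r$.

\begin{proposition}\label{connected}
For even $N$, the symmetric states on $\frac1N\Z$ whose restriction to
$\frac12\Z$ lies in $I_r$ form a connected set $\mathcal P_{N,r}$. It contains
the zero state and projects onto $I_r$. On it $|\gamma|$ is bounded by a constant
depending only on $r$.
\end{proposition}

\begin{proof}
The bound is \eqref{apriori} with $\beta=0$ and $\beta=\frac12$. Add the pairs of
classes $\pm\alpha$, $0<\alpha<\frac12$, one at a time. At each stage the set of
symmetric states over $I_r$ is bounded, and it is closed by Lemma~\ref{side}. It
suffices to show that each symmetric state has a nonempty connected set of
symmetric extensions.

Let $\mathcal C$ be the rectangle of Proposition~\ref{extend} at $\alpha$, and
let $\Gamma$ be the graph of the subdifferential of
$x\mapsto\frac12\sigma_{2\alpha}(-x,x)$. Since
$\sigma_{2\alpha}(-x,y)=\sigma_{2\alpha}(-y,x)$, a pair at $\alpha$ is compatible
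with its own reflection exactly when it lies on $\Gamma$. So the symmetric
extensions form the set $\mathcal C\cap\Gamma$, which is an arc, a point or
empty.

Extend the state to $\alpha$ and then to $-\alpha$, ignoring symmetry. This gives
$(\rho,\gamma),(\rho',\gamma')\in\mathcal C$ with
$(-\gamma,\gamma')\in\partial\sigma_{2\alpha}(-\rho',\rho)$. By monotonicity of
subdifferentials, every $(\rho^*,\gamma^*)\in\Gamma$ satisfies
$$(\gamma-\gamma^*)(\rho'-\rho^*)+(\gamma'-\gamma^*)(\rho-\rho^*)\ge0 .$$
The curve $\Gamma$ meets every line of slope $-1$ exactly once. If it missed
$\mathcal C$, it would contain a point strictly northwest, or strictly southeast,
of all of $\mathcal C$. Both terms above would then be negative.
\end{proof}

\section{Main formula}\label{sec:main}

\begin{theorem}\label{main}
For $0<\theta<1$,
$$\sigma_\theta(0)=\theta L(\theta)+(1-\theta)L(1-\theta)-\frac12
-\frac{\pi\big(1-(1-2\theta)\cos\pi\theta\big)}{4\sin\pi\theta}.$$
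\end{theorem}

The proof follows symmetric states from the zero state to a frozen one, where
Lemma~\ref{side} makes everything explicit. Along the way the Fourier
coefficients of $\rho$ and $\gamma$ behave like solutions of a Krein string
equation \cite{KK}, though we use no result from that theory.

\subsection{Fourier coefficients}

From now on $k,l$ are odd positive integers, $\cc_k(\alpha)=\cos\pi k\alpha$ and
$\sn_k(\alpha)=\sin\pi k\alpha$. On the grid $\frac1N\Z$ write
$(u\wedge v)(\alpha,\beta)=u_\alpha v_\beta-u_\beta v_\alpha$ and
$$\langle u,v\rangle=\frac1N\sum_{0\le\alpha<1}u_\alpha v_\alpha,\qquad
[\,G\,]=\frac1{N^2}\sum_{0\le\alpha<\beta<1}G(\alpha,\beta).$$
Then $[(u\wedge v)(u'\wedge v')]=\langle u,u'\rangle\langle v,v'\rangle-\langle
u,v'\rangle\langle v,u'\rangle$. For a state put
$S(\alpha,\beta)=\sigma_{\beta-\alpha}(\rho_\alpha,\rho_\beta)$ and
$$a_k=\langle\rho,\sn_k\rangle,\qquad b_k=\langle\gamma,\cc_k\rangle,\qquad
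Q_{kl}=[\,S\cdot(\cc_l\wedge\sn_k)\,].$$
For symmetric states $\langle\rho,\cc_k\rangle=\langle\gamma,\sn_k\rangle=0$. We
write $\Delta$ for the increment from a first state to a second one. Quantities
without $\Delta$ refer to the first. Implied constants may depend on $k,l,r$ but
not on $N$.

\begin{lemma}\label{fourier}
On $\mathcal P_{N,r}$ the numbers $a_k,b_k,Q_{kl}$ are $O(1)$. For any two of its
states, $\Delta a_1\Delta b_1\ge0$ and
\begin{equation}\label{R1}
\Delta Q_{kl}=b_l\,\Delta a_k+O(\Delta a_1\Delta b_1).
\end{equation}
Each of its states satisfies, up to $O(1/N)$,
\begin{equation}\label{R2}
lQ_{kl}=kQ_{lk},\qquad kQ_{kl}-lQ_{lk}=ka_kb_l-la_lb_k .
\end{equation}
\end{lemma}

\begin{proof}
Let $\chi$ be a wedge of two of the functions $\cc_k,\sn_k$. It is smooth and
vanishes when $\beta-\alpha\in\{0,1\}$. In between, therefore,
$$|\chi|\le C\sin\pi(\beta-\alpha)=C\,\cc_1\wedge\sn_1 .$$
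With \eqref{bound} and Proposition~\ref{connected} this gives the first claim.
For any two states, symmetric or not, \eqref{compat} gives
$0\le\Delta S-\gamma\wedge\Delta\rho\le\Delta\gamma\wedge\Delta\rho$. Hence
\begin{equation}\label{master}
\big|[(\Delta S-\gamma\wedge\Delta\rho)\chi]\big|\le
C\big(\langle\Delta\gamma,\cc_1\rangle\langle\Delta\rho,\sn_1\rangle
-\langle\Delta\gamma,\sn_1\rangle\langle\Delta\rho,\cc_1\rangle\big).
\end{equation}
For two symmetric states the right side is $C\Delta a_1\Delta b_1$, and
$\chi=\cc_l\wedge\sn_k$ gives \eqref{R1}.

Now let the second state be $\alpha\mapsto p_{\alpha+1/N}$. Both $S$ and $\chi$
are invariant under $(\alpha,\beta)\mapsto(\beta,\alpha+1)$, so all our sums are
invariant under translation. We may thus move the shift onto the test functions.
The right side of \eqref{master} becomes $O(N^{-2})$, and up to $O(1/N)$
$$N[\Delta S\cdot\chi]=-[S\cdot(\partial_\alpha+\partial_\beta)\chi],\qquad
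N\langle\Delta\rho,\cc_k\rangle=\pi ka_k .$$
The first error estimate holds because $(\partial_\alpha+\partial_\beta)^2\chi$
is again a combination of wedges. Taking $\chi=\sn_l\wedge\sn_k$ and
$\chi=\cc_l\wedge\cc_k$ gives the two identities in \eqref{R2}.
\end{proof}

For each $N$ and $r$ choose a \Em{final state} in $\mathcal P_{N,r}$ with
$\rho_{1/2}=r$. By connectedness, for each $t\in[0,1]$ we can choose a state in
$\mathcal P_{N,r}$ at which $a_1+b_1$ is $t$ times its final value. At $t=0$ take
the zero state and at $t=1$ the final state. Let $N\to\infty$ along a fixed free
ultrafilter on the even integers. For each $r$ we obtain bounded functions
$a_k(t),b_k(t),Q_{kl}(t)$. They satisfy $\Delta a_1\Delta b_1\ge0$ and
\eqref{R1}, and they satisfy \eqref{R2} exactly. Moreover
\begin{equation}\label{Q0}
Q_{kk}(0)=\int_0^1(1-\theta)\,\sigma_\theta(0)\sin\pi k\theta\,d\theta .
\end{equation}

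\subsection{The frozen limit}

Let $\eta(x)=\sum_{j\ge0}(-1)^j/(j+x)=\frac12(\psi(\frac{1+x}2)-\psi(\frac x2))$.
The reflection formula for $\psi$ gives
\begin{equation}\label{Lid}
\gamma^\infty_\alpha:=\tfrac12\big(L(\alpha)-L(1-\alpha)\big)
=\tfrac14\big(\eta(\alpha)-\eta(1-\alpha)+\pi\cot\pi\alpha\big).
\end{equation}
For $\operatorname{Re}w>0$ put
$$B(w)=-\tfrac12\big(\log w+\psi(w/2)+1/w\big).$$

\begin{lemma}\label{frozen}
As $r\to1$, the values at $t=1$ satisfy
$$a_k\to\frac2{\pi k},\qquad \Big(a_k-\frac2{\pi k}\Big)b_k\to0,\qquad
b_k-b_1\to B(k)-B(1),$$
$$Q_{kk}\to Q^\infty_k:=\int_0^1(1-\theta)L(1-\theta)\sin\pi k\theta\,d\theta .$$
\end{lemma}

\begin{proof}
We work with the final states; all estimates are uniform in $N$ and $r$. By
Lemma~\ref{side}, $\gamma_0\to+\infty$ as $r\to1$. For $0<\beta<1$, testing
\eqref{compat} for the pair $(0,\beta)$ at $(0,0)$ and at $(0,1)$ gives
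$\rho_\beta\ge0$ and $\gamma_0(1-\rho_\beta)\le C/\sin\pi\beta$. So $\rho\to1$
uniformly on compact subsets of $(0,1)$. Next, $-\gamma_\beta$ is a subgradient
of $\sigma_\beta(\cdot,\rho_\beta)$ at $0$. By joint continuity and
Lemma~\ref{side}, $\gamma\to\gamma^\infty$ uniformly on compact subsets of
$(0,1)$.

Inequality \eqref{apriori} with $\beta=0$ bounds $|\gamma_\alpha\sin\pi\alpha|$.
Since $|\sin\pi\beta|\le|\sin\pi\alpha|+|\sin\pi(\beta-\alpha)|$, it also bounds
$|\gamma_\alpha|(1-\rho_\beta)\sin\pi\beta$. On $[0,1]$ both $\sn_k$ and
$\cc_k-\cc_1$ are $O(\sn_1)$. Thus in each of the four limits the summands are
bounded, and converge locally uniformly off a null set. For the second limit the
summand is $\gamma_\alpha\cc_k(\alpha)(\rho_\beta-1)\sn_k(\beta)$, and for the
last we use $\sigma_\theta(1,1)=L(1-\theta)$.

It remains to show that $\int_0^1\gamma^\infty(\cc_k-\cc_1)=B(k)-B(1)$. Unfolding
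the series, each of $\eta(\alpha)$ and $-\eta(1-\alpha)$ integrates against
$\cc_k-\cc_1$ to
$$\int_0^\infty\frac{\cos\pi kx-\cos\pi x}x\,dx=-\log k .$$
Also $\int_0^1\pi\cot\pi\alpha\,(\cc_{k+2}-\cc_k)\,d\alpha=-\frac2k-\frac2{k+2}$,
which is the increment of $-2(\psi(w/2)+1/w)$ from $k$ to $k+2$. Now use
\eqref{Lid}.
\end{proof}

\subsection{Two positive matrices}

Define functions of $t$ by
$$U_{kl}=\frac{Q_{kl}-Q_{kl}(0)}k,\qquad V_{kl}=\frac{a_kb_l-kU_{kl}}l .$$

\begin{lemma}\label{psd}
For $r$ close to $1$, the matrices $U(1)$ and $V(1)$ are symmetric and positive
semidefinite.
\end{lemma}

\begin{proof}
Symmetry, for every $t$, follows from \eqref{R2} at $t$ and at $0$. By
Lemma~\ref{frozen}, $a_1(1)>0$, and hence $b_1(1)\ge0$. The sum $a_1+b_1$ is
linear in $t$ and $\Delta a_1\Delta b_1\ge0$. So $a_1$ and $b_1$ are
nondecreasing and Lipschitz.

Write $\epsilon=\Delta a_1\Delta b_1$. Applying \eqref{R1} with the two states in
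both orders gives $\Delta a_k\Delta b_l=O(\epsilon)$, and then
$$\Delta U_{kl}=b_l\,\Delta a_k/k+O(\epsilon),\qquad
\Delta V_{kl}=a_k\,\Delta b_l/l+O(\epsilon).$$
Starting from $t=0$, this shows that the entries of $U$ and $V$ are $O(a_1b_1)$.
We may therefore assume $a_1b_1>0$ at $t=1$. By symmetry,
$b_1\Delta a_k/k=b_k\Delta a_1+O(\epsilon)$ and
$a_1\Delta b_l/l=a_l\Delta b_1+O(\epsilon)$. Hence
$$b_1\,\Delta U_{kl}=b_kb_l\,\Delta a_1+O(\epsilon),\qquad
a_1\,\Delta V_{kl}=a_ka_l\,\Delta b_1+O(\epsilon).$$
For increasing $t$ the main terms are positive semidefinite, and
$\epsilon=O((\Delta t)^2)$. Suppose $a_1b_1>0$ at $t_0$. Summing over fine
partitions of $[t_0,1]$ shows that $U(1)-U(t_0)$ and $V(1)-V(t_0)$ are positive
semidefinite. By continuity $t_0$ can be chosen with $a_1b_1$ arbitrarily small,
and then $U(t_0),V(t_0)\to0$ entrywise.
\end{proof}

\begin{proposition}\label{deriv}
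For every odd $k$, $\ Q^\infty_k-Q_{kk}(0)=-B'(k)/\pi$.
\end{proposition}

\begin{proof}
Take a sequence $r_j\to1$. For $r=r_j$, $t=1$ and indices $k,l\le2j+1$ set
$$\mathsf M_{kl}=\frac{V_{kl}}{a_ka_l},\qquad
\mathsf N_{kl}=\frac{U_{kl}}{kl\,a_ka_l},\qquad y_k=\frac{b_k}{ka_k}.$$
Both matrices are positive semidefinite. The identity $kV_{kl}+lU_{kl}=a_lb_k$
becomes
$$(\mathsf M+l^2\mathsf N)\,e_l=y\qquad\text{for every }l .$$
In particular $y$ is orthogonal to the common kernel of $\mathsf M$ and
$\mathsf N$. On the orthogonal complement of that kernel define
$R_j(w)=y^{T}(\mathsf M+w^2\mathsf N)^{-1}y$. Then
$$R_j(k)=y_k,\qquad R_j'(k)=-2k\,\mathsf N_{kk}.$$
Diagonalizing $\mathsf N$ with respect to $\mathsf M+\mathsf N$ gives
$$R_j(w)=\sum_i\frac{q_i}{1-\lambda_i+\lambda_iw^2},\qquad q_i\ge0,\quad
0\le\lambda_i\le1,\quad\sum_iq_i\lambda_i=\mathsf N_{11}.$$
For $\operatorname{Re}w>0$, the real part of $(1-\lambda_i)/w+\lambda_iw$ is at
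least $\operatorname{Re}w/\max(1,|w|^2)$. So $R_j$ is analytic there, and
$$|R_j(w)-R_j(1)|\le\mathsf N_{11}\,\frac{|w^2-1|\max(1,|w|^2)}{|w|\operatorname{Re}w}.$$

By Lemma~\ref{frozen}, as $j\to\infty$,
$$\mathsf N_{kk}\to\frac{\pi^2}{4k}\big(Q_k^\infty-Q_{kk}(0)\big),\qquad
y_k-y_1\to\frac\pi2\big(B(k)-B(1)\big).$$
Thus the functions $R_j-R_j(1)$ form a normal family on $\operatorname{Re}w>0$.
Any limit has polynomial growth on $\operatorname{Re}w\ge1$, as does $B$, and
agrees with $\frac\pi2(B-B(1))$ at the odd positive integers. By Carlson's
theorem, an analytic function of polynomial growth on $\operatorname{Re}w\ge1$
which vanishes at these integers is zero. So the limit is $\frac\pi2(B-B(1))$.
Derivatives converge as well, whence $-2k\mathsf N_{kk}\to\frac\pi2B'(k)$.
\end{proof}

\subsection{The free energy}

\begin{proof}[Proof of Theorem~\ref{main}]
Symmetrize \eqref{Q0} and $Q_k^\infty$ under $\theta\mapsto1-\theta$, and let
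$G(\theta)=\theta L(\theta)+(1-\theta)L(1-\theta)-\sigma_\theta(0)$.
Proposition~\ref{deriv} reads
\begin{equation}\label{coef}
\int_0^1G(\theta)\sin\pi k\theta\,d\theta
=\frac1{\pi k}+\frac1\pi\Big(\frac12\psi'(k/2)-\frac1{k^2}\Big).
\end{equation}
The first term is $\int_0^1\frac12\sin\pi k\theta\,d\theta$. The second equals
$\frac\pi4-\frac1\pi$ at $k=1$, and changes by $-\frac1\pi(k^{-2}+(k+2)^{-2})$
from $k$ to $k+2$. The same is true of
$$\frac\pi4\int_0^1\big(1-(1-2\theta)\cos\pi\theta\big)\frac{\sin\pi k\theta}{\sin\pi\theta}\,d\theta,$$
because $\sin\pi(k+2)\theta-\sin\pi k\theta=2\sin\pi\theta\cos\pi(k+1)\theta$ and
$\int_0^1(1-2\theta)\cos\pi k\theta\,d\theta=4/(\pi k)^2$.

Multiply the difference between $G$ and its claimed value by $\sin\pi\theta$. The
result is bounded, continuous on $(0,1)$ and symmetric about $\frac12$. It is
orthogonal to all $\sin\pi k\theta/\sin\pi\theta$, that is, to all even
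polynomials in $\cos\pi\theta$. It therefore vanishes.
\end{proof}

\begin{proof}[Proof of the theorem in the introduction]
By Theorem~\ref{main} and \eqref{Lid},
$$\frac{L(1-\theta)-\sigma_\theta(0)}2
=\frac14+\frac\pi8\tan\frac{\pi\theta}2+\frac\theta4\big(\eta(1-\theta)-\eta(\theta)\big).$$
This is $\Phi(\theta)$, since $\eta(\theta)=1/\theta-\eta(1+\theta)$ and
$\eta(a)=\int_0^1x^{a-1}(1+x)^{-1}dx$. For a tiling $T$ of perimeter $O(n)$ put
$$\mathcal D(T)=\E\log Z-\tfrac12|V|\log2-\sum_e\Phi(\theta_e).$$
By \eqref{ZW},
\begin{equation}\label{defect}
2\mathcal D(T)=W(T)+\sum_e\sigma_{\theta_e}(0)+O(n).
\end{equation}
For the $n\times n$ tiling this is $o(n^2)$, by Corollary~\ref{convex} and
$\sigma_\theta(0)=\sigma_{1-\theta}(0)$. The Ising graph of that tiling is a
piece of the square lattice with parameters $\theta$ and $1-\theta$. This proves
the first formula. It follows that $\mathcal D=o(n^2)$ for dilates of any
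polygonal piece of this lattice.

Now take the box $[0,n]^3$. Cutting a tiling along $O(n)$ edges changes
$\mathcal D$ by $O(n)$, so $\mathcal D=o(n^2)$ for the lower half of the box. Add
all the cubes lying in $x_1+x_2+x_3\le n$. This changes neither $W(T)$, by
Lemma~\ref{YB} and Proposition~\ref{law}, nor the number of rhombi of each shape.
By \eqref{defect}, $\mathcal D$ is still $o(n^2)$. The new surface consists of
three flat triangular pieces and one slanted piece. Hence $\mathcal D=o(n^2)$ for
the slanted piece. Its Ising graph is a triangle of the triangular lattice with
$\sum\theta_i=1$, or of the honeycomb lattice with $\sum\theta_i=2$, according to
the choice of colors. These lattices have respectively $1$ and $\frac12$ edges of
each direction per site, which gives the other two formulas.

The special values follow from $\eta(\frac13)-\eta(\frac23)=2\log2$.
\end{proof}

\subsection{Open question}

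What are the spin correlations of this model? Bond disorder is predicted to
modify the critical Ising correlations by logarithmic factors. Our argument sees
only the terms of order $n^2$ in $\log Z$ and says nothing about these.
Proposition~\ref{law}, however, holds exactly in finite volume and may give
access to them.

\end{document}
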